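\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Two phase transitions in the support of the fractional\\ stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Non-negative solutions of the heat equation with noise $u^\gamma\dot W$, $0<\gamma<1$, preserve compact support. When the Laplacian is replaced by the generator of a symmetric stable process of index $\alpha\in(1,2)$ and $\gamma=1/2$, the support instead fills the line at once. We determine what happens to this non-local equation for every $\gamma\in(0,1)$. At a fixed time, the set on which a non-zero solution is positive is bounded if $\gamma<1/2$, is dense but of finite Lebesgue measure if $1/2\le\gamma<(\alpha+1)/(2\alpha)$, and has full measure if $\gamma\ge(\alpha+1)/(2\alpha)$. In the first regime there are exceptional times at which the support is unbounded, and we show that they have Hausdorff dimension $(\alpha+1-2\gamma)/(2\alpha(1-\gamma))$. The proofs adapt the counting of excursions by which Kyprianou, Pagett, Rogers and Schweinsberg analysed the fast fragmentation-coalescence process.
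\end{abstract}

\section{Introduction}

This paper concerns two mechanisms that pull the support of a random field in opposite directions. Long-range jumps deposit mass everywhere, while a non-Lipschitz noise destroys small amounts of mass very quickly. Both are present in the equation
\begin{equation}\label{spde}
\partial_tu=Lu+u^\gamma\dot W,\qquad t>0,\ x\in\R,
\end{equation}
where $L=-(-\Delta)^{\alpha/2}$ with $1<\alpha<2$, $0<\gamma<1$, and $\dot W$ is space-time white noise. Throughout, $u_0$ is a deterministic, continuous, non-negative function with compact support which is not identically zero, and $u$ is any non-negative solution in the sense of Definition \ref{def}. We study the open set
\[
U_t=\{x\in\R:u_t(x)>0\},
\]
whose closure is the support of $u_t$.

Recall what happens when $L$ is the Laplacian. The support then remains compact for every $\gamma<1$. This is due to Iscoe \cite{Iscoe} for $\gamma=1/2$, to Shiga \cite{Shiga} for $\gamma\le1/2$ and to Mueller and Perkins \cite{MP} for $1/2<\gamma<1$, and Krylov \cite{Krylov} gave a more general proof. For linear noise the solution is strictly positive, by a theorem of Mueller \cite{Mueller}. Recent work on second-order equations allows irregular drifts \cite{MW} and initial data without compact support \cite{HKY}.

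Much less is known for the non-local equation. Chen and Kim \cite{CK} proved strict positivity for Lipschitz coefficients. When $\gamma=1/2$, the solution is the density of a stable superprocess \cite{KS}, and Perkins \cite{Perkins} and Evans and Perkins \cite{EP} showed that its support at a fixed time is either empty or the whole line. Hughes \cite{Hughes} studied the positivity of the densities of stable superprocesses, and identified a threshold in the branching index for almost sure positivity at a given point. These results on superprocesses rely on the branching property, which \eqref{spde} has only when $\gamma=1/2$.

The closest earlier work is that of Hughes and Ortgiese \cite{HO}, who considered analogous systems of stochastic differential equations on $\Z^d$. For exponents below $1/2$ they proved that the support is compact at almost all times and, in a special case, that it is unbounded on a dense set of times. They expect similar results to hold for non-local stochastic partial differential equations. To our knowledge the behaviour of the support of \eqref{spde} has remained open for all $\gamma\in(0,1)\setminus\{1/2\}$. It turns out to be governed by the two exponents
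\[
\kappa:=\frac{\alpha-1}{2\alpha(1-\gamma)},\qquad
\theta:=\kappa+\frac1\alpha=\frac{\alpha+1-2\gamma}{2\alpha(1-\gamma)} .
\]
Note that $\theta<1$ if and only if $\gamma<1/2$. Our first result confirms the expectation of \cite{HO} for \eqref{spde}, at every fixed time, and shows that the range $\gamma<1/2$ cannot be enlarged.

\begin{theorem}[Phase transition]\label{thm1}\mbox{}
\begin{enumerate}
\item[(i)] If $0<\gamma<1/2$ then, for each $t>0$, the set $U_t$ is almost surely bounded.
\item[(ii)] If $1/2\le\gamma<1$ then, for each $t>0$, the set $U_t$ is almost surely either empty or dense in $\R$. If $\gamma>1/2$ then, almost surely, this holds for all $t>0$ simultaneously.
\end{enumerate}
\end{theorem}

A dense open set may still be small. In this respect there is a second transition, which has the same form as the one in \cite{Hughes}. It takes place when $\kappa=1$, that is, at
\[
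\gamma_c:=\frac{\alpha+1}{2\alpha}\in(3/4,1).
\]

\begin{theorem}[Size of the positivity set]\label{thm2}\mbox{}
\begin{enumerate}
\item[(i)] If $1/2\le\gamma<\gamma_c$ then, for each $t>0$, there is a constant $C$ such that
\[
\frac{C^{-1}}{(1+|x|)^{1+\alpha}}\le\PP(u_t(x)>0)\le\frac{C}{(1+|x|)^{1+\alpha}},\qquad x\in\R .
\]
In particular, $U_t$ almost surely has finite Lebesgue measure.
\item[(ii)] If $\gamma_c\le\gamma<1$ then, for each $t>0$ and $x\in\R$, we have $u_t(x)>0$ almost surely on $\{U_t\ne\emptyset\}$. In particular, $U_t$ is almost surely either empty or of full measure. If $\gamma>\gamma_c$ then, almost surely, $U_t\in\{\emptyset,\R\}$ for all $t>0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm1} (i) leaves room for exceptional times at which the jumps win. Such times occur throughout the life of the solution, and $\theta$ measures how many there are.

\begin{theorem}[Hausdorff dimension]\label{thm3}
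Suppose $0<\gamma<1/2$, and let $Z=\{t>0:U_t\text{ is unbounded}\}$. Almost surely, $\dim(Z\cap I)=\theta$ for every open interval $I\subset(0,\infty)$ containing a time $t$ with $U_t\neq\emptyset$.
\end{theorem}

The idea behind these results comes from the work of Kyprianou, Pagett, Rogers and Schweinsberg \cite{KPRS} on Kingman's coalescent with shattering of blocks. There, for a parameter $\vartheta$ of the model, the number of excursions from infinity which reach $k$ blocks is proportional to $k^\vartheta$, and each spends a time of order $k^{-2}$ at that level. The process comes down from infinity exactly when the resulting occupation times are summable, that is, when $\vartheta<1$. The same count of excursions shows that the set of times spent at infinity then has dimension $\vartheta$.

Informally, the corresponding count for \eqref{spde} runs as follows. A bump of the solution which lives for a time $h$ has width $h^{1/\alpha}$, height $h^\kappa$ and hence mass $h^\theta$. Jumps feed mass into any empty interval at a steady rate, and the noise preserves mass on average. Thus about $h^{-\theta}$ such bumps arise there per unit time. They occupy a fraction $h^{1-\theta}$ of time and a fraction $h^{1-\kappa}$ of space-time. Summing over dyadic $h$ gives the two thresholds, with each critical case on the divergent side, and suggests the dimension.

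In contrast with \cite{KPRS}, we have no renewal structure: bumps interact, and they create further bumps next to themselves. We replace the excursion measure by an occupation estimate for stopped local masses (Lemma \ref{occ}). This estimate is linear in the incoming mass, and so can be iterated through all scales. Neither uniqueness nor the Markov property of $u$ is used. The use of quadratic variation on a nested family of regions goes back to Krylov \cite{Krylov}, and semimartingales with a lower bound on their quadratic variation are also the basis of \cite{HO}.

We begin in Section 2 with the estimates that identify $h^\kappa$ as the height belonging to the time scale $h$. Sections 3, 4 and 5 then contain the proofs of the three theorems in turn.

\section{Background}

We write $\ip fg=\int fg\,\dd x$, and set
\[
w(x)=(1+|x|)^{-1-\alpha},\qquad \nu=\frac{\alpha-1}{2\alpha}=\kappa(1-\gamma).
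\]
The letters $c$ and $C$ denote positive finite constants which may change from line to line. They may depend on $\alpha$, $\gamma$, $u_0$ and a fixed time horizon. Let $P_t$ be the semigroup generated by $L$ and $p_t$ its density. It is classical \cite{BG} that
\begin{equation}\label{kernel}
c\min\{t^{-1/\alpha},t|x|^{-1-\alpha}\}\le p_t(x)\le C\min\{t^{-1/\alpha},t|x|^{-1-\alpha}\}.
\end{equation}
Since $w(x-y)\ge w(x)w(y)$, it follows that for $f\ge0$ and $0<h\le1$,
\begin{equation}\label{feed}
P_hf(x)\ge c\,h\,w(x)\ip fw .
\end{equation}
By considering the larger of $s,t$ and the larger of $|x|,|y|$, we also obtain from \eqref{kernel} the `3P inequality' $p_s(x)\wedge p_t(y)\le Cp_{s+t}(x+y)$ of \cite{BJ}. Hence
\begin{equation}\label{3p}
p_s(x)p_t(y)\le C(s^{-1/\alpha}+t^{-1/\alpha})\,p_{s+t}(x+y).
\end{equation}

\begin{definition}\label{def}
Let $W$ be a white noise with respect to a filtration $(\F_t)$ satisfying the usual conditions. A solution of \eqref{spde} is a non-negative, adapted, jointly continuous random field $u$ such that $\sup_{t\le t_1,\,x\in\R}\E[u_t(x)^q]<\infty$ for all finite $t_1$ and $q\ge1$, and such that for each $(t,x)$, almost surely,
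\[
u_t(x)=P_tu_0(x)+\int_0^t\!\!\int p_{t-v}(x-y)u_v(y)^\gamma\,W(\dd v,\dd y).
\]
\end{definition}

Solutions are constructed in the usual way \cite{Shiga,MP}. One replaces $z^\gamma$ by Lipschitz functions vanishing at zero, for which solutions are non-negative \cite{CK}, and passes to a weak limit. Nothing below depends on the construction.

By the stochastic Fubini theorem, the equation may be restarted at any time $s$. In particular, $\E[u_t(x)\mid\F_s]=P_{t-s}u_s(x)$, and this is a continuous martingale in $s\in[0,t]$. Moreover, for $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{weak}
\ip{u_t}\phi=\ip{u_0}\phi+\int_0^t\ip{u_v}{L\phi}\,\dd v+M_t(\phi),\qquad
[M(\phi),M(\psi)]_t=\int_0^t\ip{u_v^{2\gamma}}{\phi\psi}\,\dd v,
\end{equation}
where $M(\phi)$ is a continuous square-integrable martingale. Note that $|L\phi|\le C_\phi w$. By \eqref{kernel} and the elementary bound $w*w\le Cw$, we have on bounded time intervals
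\begin{equation}\label{mean}
\E[u_t(x)]\le Cw(x),\qquad \E\ip{u_t}{w(\cdot-x)}\le Cw(x).
\end{equation}

The first part of the next lemma is a version of the moment bounds for rough initial data of Chen and Dalang \cite{CD}.

\begin{lemma}\label{mom}
Let $q\ge2$, $s\ge0$, $h>0$, $x\in\R$ and $N=P_hu_s(x)$. Then
\begin{enumerate}
\item[(i)] $\E[|u_{s+h}(x)-N|^q\mid\F_s]^{1/q}\le C_q\,h^\nu(N+h^\kappa)^\gamma$;
\item[(ii)] $\E[u_{s+h}(x)^2\mid\F_s]\le CN(N+h^\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\|\cdot\|$ for the $L^q$ norm conditional on $\F_s$. Let $a=Ah^\kappa$, with $A\ge1$ to be chosen, and for $0<v\le h$ set
\[
n(v,y)=P_v(u_s+a)(y),\qquad g(v,y)=\|u_{s+v}(y)\|^2+a^2 .
\]
Define $\mathcal Kf(v,y)=\int_0^v\!\int p_{v-v'}(y-z)^2f(v',z)\,\dd z\,\dd v'$. The function $z\mapsto p_{v-v'}(y-z)n(v',z)$ has integral $n(v,y)$. By \eqref{3p}, it is bounded by $C\big((v')^{-1/\alpha}+(v-v')^{-1/\alpha}\big)n(v,y)$. As $\alpha>1$, we deduce that
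\begin{equation}\label{K}
\mathcal K(n^2)\le Ch^{2\nu}n^2,\qquad \mathcal K1\le Ch^{2\nu}.
\end{equation}
The inequalities of Burkholder, Minkowski and Jensen give
\begin{equation}\label{bdg}
\|u_{s+v}(y)-P_vu_s(y)\|^2\le C_q\,\mathcal K(g^\gamma)(v,y).
\end{equation}
Since $g^\gamma\le a^{2\gamma-2}g$, it follows that $g\le2n^2+\mathcal K'g$, where $\mathcal K'=2C_qa^{2\gamma-2}\mathcal K$. Now $a^{2\gamma-2}h^{2\nu}=A^{2\gamma-2}$, so by \eqref{K} we can choose $A$, depending only on $\alpha,\gamma,q$, so that $\mathcal K'(n^2)\le n^2/2$ and $\mathcal K'1\le1/2$. Iterating gives $g\le4n^2+(\mathcal K')^jg$ for every $j$. The last term has mean at most $2^{-j}\sup\E[g]$, and so $g\le4n^2$ almost surely. Finally, H\"older's inequality and \eqref{K} give
\[
\mathcal K(n^{2\gamma})\le(\mathcal K(n^2))^\gamma(\mathcal K1)^{1-\gamma}\le Ch^{2\nu}n^{2\gamma},
\]
and (i) follows from \eqref{bdg}.

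(ii) Let $t=s+h$ and $N_v=\E[u_t(x)\mid\F_v]$. By (i), $\E[u_t(x)^2\mid\F_v]\le C(N_v+h^\kappa)^2$ for $v\in[s,t]$. By right-continuity, this holds also at stopping times. It proves (ii) on $\{N\ge h^\kappa\}$. On the complement, let $\tau$ be the first time $v\geq s$ with $N_v=h^\kappa$. Then $\PP(\tau\le t\mid\F_s)\le Nh^{-\kappa}$, and $u_t(x)\le h^\kappa$ if $\tau>t$. Hence $\E[u_t(x)^2\mid\F_s]\le h^\kappa N+Ch^{2\kappa}\cdot Nh^{-\kappa}$.
\end{proof}

\begin{lemma}\label{reg}
Almost surely, for all $0<t_0<t_1<\infty$, the field $u$ is bounded on $[0,t_1]\times\R$ and uniformly H\"older continuous of order $\nu/2$ on $[t_0,t_1]\times\R$.
\end{lemma}

\begin{proof}
The function $P_tu_0(x)$ is bounded, and is Lipschitz on $[t_0,t_1]\times\R$. It remains to consider $V_t(x)=u_t(x)-P_tu_0(x)$. Let $D=V_t(x)-V_{t'}(x')$ for two points of $[0,t_1]\times[n-1,n+1]$ at distance $d$, where $n\in\Z$. With $p_v=0$ for $v\le0$, Plancherel's identity gives the standard bound
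\[
\int_0^{t_1}\!\!\int\big(p_{t-v}(x-y)-p_{t'-v}(x'-y)\big)^2\dd y\,\dd v\le C\big(|t-t'|^{2\nu}+|x-x'|^{\alpha-1}\big).
\]
Hence $\E|D|^q\le C_qd^{\nu q}$ for all $q\geq2$. Also $\E|D|\le Cw(n)$ by \eqref{mean}, so
\[
\E|D|^q\le(\E|D|)^{3/4}(\E|D|^{4q-3})^{1/4}\le C_qw(n)^{3/4}d^{\nu(q-3/4)}.
\]
For large $q$, Kolmogorov's criterion shows that the $\nu/2$-H\"older seminorm $H_n$ of $V$ on this rectangle satisfies $\E[H_n^q]\le C_qw(n)^{3/4}$. This is summable in $n$, so $\sup_nH_n<\infty$ almost surely. As $V_0=0$, the result follows.
\end{proof}

We can now show that, at all points at once, heights well above $h^\kappa$ are little affected by the noise over a time $h$.

\begin{proposition}\label{unif}
Let $0<\eps<\kappa$ and $0<t_0<t_1$. Almost surely, for all sufficiently small $h$,
\[
|u_{s+h}(x)-P_hu_s(x)|\le\tfrac12P_hu_s(x)+h^{\kappa-\eps}\qquad\text{for all }s\in[t_0,t_1],\ x\in\R .
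\]
\end{proposition}

\begin{proof}
Fix $s\le t_1+1$, $h\le1$ and $x$. With $N=P_hu_s(x)$, let $B$ be the event that $|u_{s+h}(x)-N|>\frac12(N+h^{\kappa-\eps})$. Since
\[
h^\nu(N+h^\kappa)^\gamma\le h^{\eps(1-\gamma)}(N+h^{\kappa-\eps}),
\]
Lemma \ref{mom} (i) gives $\PP(B)\le C_qh^{q\eps(1-\gamma)}$ for every $q\geq2$. Markov's inequality and \eqref{mean} give $\PP(B)\le Ch^{-\kappa}w(x)$. Combining the two, for every $m$ we have $\PP(B)\le Ch^mw(x)^{3/4}$, with $C$ depending on $m$ and $\eps$.

Let $j\geq2$ be a fixed integer. By the Borel--Cantelli lemma, almost surely for all large $k$, the event $B$ fails for every triple $(s,h,x)\in(2^{-jk}\Z)^3$ with $0\le s\le t_1+1$ and $2^{-k-1}\le h\le2^{-k}$. By Lemma \ref{reg} and the scaling of $p_h$, both $u_{s+h}(x)$ and $P_hu_s(x)$ are uniformly H\"older in $(s,h,x)\in[t_0/2,t_1+1]\times[0,1]\times\R$, with a deterministic exponent. If $j$ is large enough, moving to the nearest such triple therefore changes them by $o(h^\kappa)$, and changes $h^{\kappa-\eps}$ by a factor $1+o(1)$. This proves the claim.
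\end{proof}

The last result of this section expresses the fact that jumps bring mass to wherever there is none.

\begin{lemma}\label{test}
If $\phi\in C_c^\infty(\R)$ is non-negative and not identically zero, then there are constants $c_\phi,A_\phi>0$ such that $L\phi+A_\phi\phi^2\ge c_\phi w$ on $\R$.
\end{lemma}

\begin{proof}
If $\phi(y)=0$, then $L\phi(y)$ is a fixed positive multiple of $\int\phi(z)|z-y|^{-1-\alpha}\dd z$. Hence $L\phi(y)\ge2c_\phi w(y)$ for some $c_\phi>0$ not depending on $y$. As $L\phi$ is continuous, $\{L\phi\le c_\phi w\}$ is a compact subset of $\{\phi>0\}$. On this set $\phi^2$ is bounded away from zero, and it suffices to take $A_\phi$ large.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $\phi\in C_c^\infty(\R)$ be non-negative, let $X_v=\ip{u_v}\phi$, and let $S$ be a stopping time. For deterministic $s\le s'$, define
\[
\mathcal E=\E[X_s;S>s]+\int_s^{s'}\E\big[|\ip{u_v}{L\phi}|;S>v\big]\dd v .
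\]
This bounds the expected mass which is present at time $s$ or arrives before $s'\wedge S$. Indeed, by \eqref{weak} and optional stopping, $\E[X_{\tau\wedge S};S>s]\le\mathcal E$ for every stopping time $\tau$ with values in $[s,s']$. In particular, if $m>0$ and $T=\inf\{v\ge s:X_v\ge m\}$, then
\begin{equation}\label{stop}
\sup_{s\le v\le s'}\E[X_v;S>v]\le\mathcal E,\qquad \PP(T\le s',\,T<S)\le\mathcal E/m .
\end{equation}
The next lemma says that, if the noise is strong, this mass spends little time below the level $m$.

\begin{lemma}\label{occ}
Let $\rho\in[1,2)$, $m,\Lambda>0$ and $\ell=s'-s>0$. Let $Y_v=\int_Du_v\,\dd x$, where $D$ is an interval on which $\phi=1$. Suppose that
\[
X_v\le m\quad\text{and}\quad\ip{u_v^{2\gamma}}{\phi^2}\ge\Lambda Y_v^\rho\qquad\text{whenever }s\le v\le s'\text{ and }v<S .
\]
Then, for a constant $C$ depending only on $\rho$,
\[
\frac1\ell\int_s^{s'}\E[Y_v;S>v]\,\dd v\le C\Big(\frac{m^{2-\rho}}{\Lambda\ell}\Big)^{1/\rho}\mathcal E .
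\]
\end{lemma}

\begin{proof}
The function $F(z)=|z|^{3-\rho}$ is convex and has an absolutely continuous derivative, so It\^o's formula applies to it. On $[0,m]$ we have $F(z)\le m^{2-\rho}z$ and $0\le F'(z)\le2m^{2-\rho}$. Applying the formula on $\{S>s\}$, between the times $s$ and $s'\wedge S$, and taking expectations gives
\[
\frac{(3-\rho)(2-\rho)}2\int_s^{s'}\E\big[\Lambda X_v^{1-\rho}Y_v^\rho;\,X_v>0,\,S>v\big]\dd v\le3m^{2-\rho}\mathcal E .
\]
Since $Y\le X$, this is the claim when $\rho=1$. For $\rho>1$, write $Y=(X^{1-\rho}Y^\rho)^{1/\rho}X^{1-1/\rho}$ on $\{X>0\}$, and use H\"older's inequality and the first bound in \eqref{stop}.
\end{proof}

We now count the bumps of each size which visit a given unit interval. Put $h_k=2^{-k}$, and call $[jh_k,(j+1)h_k)$, $j\in\Z$, the dyadic intervals of generation $k$.

\begin{lemma}\label{count}
Suppose $\gamma<1/2$. Let $0<\eps<\min\{\kappa,(1-\theta)/2\}$ and $0<2t_0<t_1$. For every sufficiently large integer $K$ there are an event $\Omega_K$ and events $B(n,I)$, indexed by $n\in\Z$ and by the dyadic intervals $I$ of generation at least $K$ which meet $[2t_0,t_1]$, with the following properties.
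\begin{enumerate}
\item[(a)] Almost surely, $\Omega_K$ occurs for all large $K$.
\item[(b)] If $I$ has generation $k$, then $\PP(B(n,I))\le C_K\,k^4h_k^{1-\theta-\eps}w(n)$.
\item[(c)] On $\Omega_K$, if $t\in[2t_0,t_1]$ and $U_t$ meets $[n,n+1]$, then $B(n,I)$ occurs for some $I\ni t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $K$ so large that $2h_K\le t_0\wedge1$. Let $\sigma_K$ be the infimum of the times $v\ge t_0$ at which either $\sup_xu_v(x)>K$, or
\[
u_v(x)>2P_{h_k}u_{v-h_k}(x)+h_k^{\kappa-\eps}\quad\text{for some }x\in\R\text{ and }k\ge K .
\]
This is a stopping time. By Lemma \ref{reg} and Proposition \ref{unif}, the events $\Omega_K=\{\sigma_K>t_1+1\}$ satisfy (a). Below, constants written $C$ do not depend on $K$, $k$, $n$ or $t$.

Fix $n$, and let $D_j=[n-1/j,\,n+1+1/j]$. Choose smooth functions $\phi_k$ such that $\mathbf 1_{D_{2k+1}}\le\phi_k\le\mathbf 1_{D_{2k}}$ and $\|\phi_k''\|_\infty\le Ck^4$. Then $|L\phi_k|\le Ck^4w(\cdot-n)$, so by \eqref{mean},
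\begin{equation}\label{influx}
\E|\ip{u_v}{L\phi_k}|\le Ck^4w(n),\qquad v\le t_1+1 .
\end{equation}
Write $X^k_v=\ip{u_v}{\phi_k}$ and $Y^k_v=\int_{D_{2k+2}}u_v\,\dd x$, so that $X^{k+1}\le Y^k\le X^k$.

Given $t\in[2t_0,t_1]$, set $s_k=(\lfloor t/h_k\rfloor-1)h_k$ for $k\ge K$. Then
\[
t_0\le s_k,\qquad s_k+h_{k+1}\le s_{k+1}\le t<s_k+2h_k .
\]
Let $m_k=h_k^{\theta+\eps}$, and define
\[
T_k=\inf\{v\ge s_k:X^k_v\ge m_k\},\qquad S_{K-1}=\sigma_K,\qquad S_k=S_{k-1}\wedge T_k .
\]
The times $s_K,\dots,s_k$ depend on $t$ only through the dyadic interval $I$ of generation $k$ containing it. We may therefore define
\[
B(n,I)=\{T_k\le s_k+2h_k,\ T_k<S_{k-1}\}.
\]
If $U_t$ meets $[n,n+1]$, then $X^k_t\ge\int_n^{n+1}u_t\,\dd x>m_k$ for large $k$. Let $k\ge K$ be the least integer with $T_k\le t$. On $\Omega_K$ we have $S_{k-1}>t$, and this proves (c).

To prove (b), we first bound the height of $u$. Let $h=h_{k+2}$, $s_k+h\le v<S_k$ and $x\in D_{2k+2}$. At time $v-h$, the mass in $D_{2k+1}$ is at most $m_k$ and $u$ is at most $K\le k$. The distance from $x$ to the complement of $D_{2k+1}$ is at least $ck^{-2}$. Hence, by \eqref{kernel} and because $\kappa<1$,
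\[
P_hu_{v-h}(x)\le Ch^{-1/\alpha}m_k+Ck^{1+2\alpha}h\le Ch_k^\kappa .
\]
As $v<\sigma_K$, it follows that $u_v\le Ch_k^{\kappa-\eps}$ on $D_{2k+2}$. Since $2\gamma<1$, this gives
\[
\ip{u_v^{2\gamma}}{\phi_k^2}\ge c\,h_k^{-(\kappa-\eps)(1-2\gamma)}\,Y_v^k .
\]
We may thus apply Lemma \ref{occ} with $\rho=1$, $m=m_k$ and $S=S_k$, on the interval $[s_k+h_{k+2},s_k+h_{k+1}]$. Using the identity $\theta+(1-2\gamma)\kappa=1$, we see that $m/(\Lambda\ell)\le Ch_k^{2\gamma\eps}$.

Let $e_k=\E[X^k_{s_k};S_{k-1}>s_k]$. By \eqref{stop} and \eqref{influx}, the quantity $\mathcal E$ in this application is at most $e_k+Ck^4h_kw(n)$. Likewise, for each $v$ in the same interval,
\[
e_{k+1}\le\E[Y^k_v;S_k>v]+Ck^4h_kw(n).
\]
Averaging over $v$, we obtain
\[
e_{k+1}\le Ch_k^{2\gamma\eps}e_k+Ck^4h_kw(n).
\]
If $K$ is large, the coefficient of $e_k$ is at most $1/4$. As $e_K\le Cw(n)$, induction gives $e_k\le C_Kk^4h_kw(n)$ for all $k\geq K$. Finally, by the second bound in \eqref{stop},
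\[
\PP(B(n,I))\le m_k^{-1}\big(e_k+Ck^4h_kw(n)\big),
\]
which proves (b).
\end{proof}

On the divergent side, every scale has a chance of being occupied which is bounded below. The following lemma turns this into an almost sure statement. We use the convention $0/0=0$.

\begin{lemma}\label{zeroone}
Let $t>0$, and let $X\ge0$ be a square-integrable measurable function of $u_t$. Then $X>0$ almost surely on the event
\[
\limsup_{j\to\infty}\frac{\E[X\mid\F_{t-1/j}]^2}{\E[X^2\mid\F_{t-1/j}]}>0 .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the ratio is at most $\PP(X>0\mid\F_{t-1/j})$. By continuity of $u$, the variable $X$ is measurable with respect to $\sigma(\bigcup_j\F_{t-1/j})$. L\'evy's zero-one law now shows that this conditional probability converges to $\mathbf 1_{\{X>0\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) Choose $t_0,t_1$ with $t\in[2t_0,t_1]$. By Lemma \ref{count} (b),
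\[
\sum_{n\in\Z}\ \sum_{I\ni t}\PP(B(n,I))<\infty ,
\]
so only finitely many of these events occur. By (c), on $\Omega_K$ the set $U_t$ meets only finitely many of the intervals $[n,n+1]$. The result follows from (a).

(ii) Let $\phi\in C_c^\infty(\R)$ be non-zero with $0\le\phi\le1$, and let $X_v=\ip{u_v}\phi$. It suffices to prove each assertion with `$U_t$ is dense' replaced by `$X_t>0$', since we may then let $\phi$ run through a countable family containing a function supported in each rational interval.

Fix $t>0$ and $0<h<t\wedge1$. By \eqref{feed},
\[
\mu_h:=\E[X_t\mid\F_{t-h}]=\ip{P_hu_{t-h}}\phi\ge c\,h\ip w\phi\ip{u_{t-h}}w .
\]
As $1\le2\gamma\le2$, we have $u^{2\gamma}\le u+u^2$. Hence, by Lemma \ref{mom} (ii),
\begin{align*}
\mathrm{Var}(X_t\mid\F_{t-h})&=\int_0^h\big\langle\E[u_{t-h+v}^{2\gamma}\mid\F_{t-h}],(P_{h-v}\phi)^2\big\rangle\,\dd v\\
&\le C(1+\|u_{t-h}\|_\infty)\int_0^h\ip{P_vu_{t-h}}{P_{h-v}\phi}\,\dd v
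=C(1+\|u_{t-h}\|_\infty)\,h\mu_h .
\end{align*}
By Lemma \ref{reg}, $\|u_{t-h}\|_\infty$ stays bounded and $\ip{u_{t-h}}w\to\ip{u_t}w$ as $h\downarrow0$. So Lemma \ref{zeroone} shows that $X_t>0$ almost surely on $\{U_t\ne\emptyset\}$.

Now suppose $\gamma>1/2$. Fix a rational $s>0$ and $K\in\N$. Let $\tau$ be the infimum of the times $v\ge s$ at which either $\ip{u_v}w<1/K$, or the sum of the supremum and the $\nu/2$-H\"older seminorm of $u_v$ exceeds $K$. For $s\le v<\tau$, the H\"older bound gives $\|\phi u_v\|_\infty\le C'X_v^{\nu/(2+\nu)}$, where $C'$ denotes constants depending on $K$ and $\phi$. Thus, with $\beta=(2\gamma-1)\nu/(2+\nu)>0$,
\[
\ip{u_v^{2\gamma}}{\phi^2}\le\|\phi u_v\|_\infty^{2\gamma-1}X_v\le C'X_v^{1+\beta}.
\]
By Lemma \ref{test}, also $\ip{u_v}{L\phi}\ge c_\phi/K-A_\phi X_v$. While $X_v>0$ and $v<\tau$, the drift of $\log X_v$ is therefore at least
\[
\frac{c_\phi/K-A_\phi X_v-C'X_v^\beta}{X_v}.
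\]
This is bounded below, because $X_v$ is bounded and the numerator is positive for small $X_v$. So, on $\{X_s>0\}$ and until $\tau$ or the first zero of $X$, the process $-\log X_v-C'(v-s)$ is a local supermartingale which is bounded below on bounded time intervals. It cannot tend to $+\infty$ in finite time. Hence $X$ has no zero in $[s,\tau)$.

Almost surely, this conclusion and the fixed-time result hold for all rational $s$ and all $K$. Given any $t>0$ with $U_t\ne\emptyset$, choose a rational $s\in(0,t)$ such that $U_v\ne\emptyset$ for $v\in[s,t]$. Then $X_s>0$, and Lemma \ref{reg} gives $\tau>t$ for large $K$. Thus $X_t>0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We repeat the count of Lemma \ref{count} on intervals which shrink to a point. The mass sent in from neighbouring scales is no longer negligible. We show that it can be made to grow by an arbitrarily small factor from one scale to the next.

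\begin{lemma}\label{point}
If $1/2\le\gamma<\gamma_c$ and $t>0$, then there is a constant $C$ such that $\PP(u_t(x)>0)\le Cw(x)$ for all $x\in\R$.
\end{lemma}

\begin{proof}
Fix a smooth $\phi$ with $\mathbf 1_{[-1/2,1/2]}\le\phi\le\mathbf 1_{[-1,1]}$. For $k\ge0$, set
\[
r_k=2^{-k},\qquad\phi_k(y)=\phi\Big(\frac{y-x}{r_k}\Big),\qquad X^k_v=\ip{u_v}{\phi_k},\qquad Y^k_v=\int_{|y-x|\le r_k/2}u_v(y)\,\dd y .
\]
Again $X^{k+1}\le Y^k\le X^k$. By scaling, and by considering the dyadic shell around $x$ which contains $y$,
\begin{equation}\label{shell}
|L\phi_k(y)|+|L\phi_{k+1}(y)|\le\frac{Cr_k}{(r_k+|y-x|)^{1+\alpha}}\le Cr_k\Big(w(y-x)+\sum_{j=0}^kr_j^{-1-\alpha}\phi_j(y)\Big).
\end{equation}
Let $\delta\in(0,t\wedge1)$ and $\eta>0$ be parameters. Until they are fixed, no constant will depend on them, nor on $k$ or $x$. Define
\[
s_k=t-\delta r_k^\alpha,\qquad m_k=\eta r_k^{1+\alpha\kappa},\qquad T_k=\inf\{v\ge s_k:X^k_v\ge m_k\},
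\]
and let $S_{-1}=\infty$ and $S_k=S_{k-1}\wedge T_k$. Finally, put
\[
z_k=r_k^{-1-\alpha}\sup_{s_k\le v\le t}\E[X^k_v;S_{k-1}>v],\qquad J_k=w(x)+\sum_{j=0}^kz_j .
\]
By \eqref{mean}, $J_0\le Cw(x)$. Since $s_j$ increases and $S_j$ decreases with $j$, \eqref{shell} and \eqref{mean} give
\begin{equation}\label{flux}
\E\big[|\ip{u_v}{L\phi_k}|+|\ip{u_v}{L\phi_{k+1}}|;\,S_{k-1}>v\big]\le Cr_kJ_k,\qquad s_k\le v\le t .
\end{equation}

As $2\gamma\ge1$, Jensen's inequality gives $\ip{u_v^{2\gamma}}{\phi_k^2}\ge r_k^{1-2\gamma}(Y^k_v)^{2\gamma}$. We apply Lemma \ref{occ} with $\rho=2\gamma$, $m=m_k$ and $S=S_k$ on the interval $[s_k,s_{k+1}]$, whose length is at least $\delta r_k^\alpha/2$. By \eqref{flux}, $\mathcal E\le Cr_k^{1+\alpha}J_k$. The powers of $r_k$ in $m^{2-\rho}/(\Lambda\ell)$ cancel, because
\[
(1+\alpha\kappa)(2-2\gamma)+(2\gamma-1)-\alpha=0 .
\]
Choose $\eta$ so that $\eta^{2-2\gamma}=\delta^{1+2\gamma}$. The average of $\E[Y^k_v;S_k>v]$ over $[s_k,s_{k+1}]$ is then at most $C\delta r_k^{1+\alpha}J_k$.

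For $s_k\le v\le s_{k+1}\le v'\le t$, it follows from \eqref{stop} and \eqref{flux} that
\[
\E[X^{k+1}_{v'};S_k>v']\le\E[Y^k_v;S_k>v]+C\delta r_k^{1+\alpha}J_k .
\]
Averaging over $v$ gives $z_{k+1}\le C_0\delta J_k$ for a constant $C_0$. Therefore $J_k\le C(1+C_0\delta)^kw(x)$. Since $\kappa<1$, we can now fix $\delta$ so that $1+C_0\delta<2^{\alpha(1-\kappa)}$.

If $u_t(x)>0$, then by continuity $X^k_t>m_k$ for large $k$. The least $k$ with $T_k\le t$ satisfies $T_k<S_{k-1}$. Using \eqref{stop} and \eqref{flux} once more,
\[
\PP(u_t(x)>0)\le\sum_{k\ge0}\frac{Cr_k^{1+\alpha}J_k}{m_k}\le\frac{Cw(x)}\eta\sum_{k\ge0}(1+C_0\delta)^k2^{-k\alpha(1-\kappa)},
\]
and the series converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) The upper bound is Lemma \ref{point}. For the lower bound, let $N=P_tu_0(x)$, which lies between two positive multiples of $w(x)$ by \eqref{kernel}. The Cauchy--Schwarz inequality and Lemma \ref{mom} (ii) give
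\[
\PP(u_t(x)>0)\ge\frac{N^2}{\E[u_t(x)^2]}\ge\frac{N}{C(N+t^\kappa)} .
\]
Integrating the upper bound over $x$ shows that the Lebesgue measure of $U_t$ has finite mean.

(ii) Here $\kappa\ge1$. For $0<h<t\wedge1$, let $N_h=P_hu_{t-h}(x)$. By \eqref{feed} and Lemma \ref{reg}, almost surely for all $t>0$ and $x\in\R$,
\begin{equation}\label{Nh}
\liminf_{h\downarrow0}\frac{N_h}h\ge c\,w(x)\ip{u_t}w .
\end{equation}
For fixed $(t,x)$, Lemma \ref{mom} (ii) gives
\[
\frac{\E[u_t(x)\mid\F_{t-h}]^2}{\E[u_t(x)^2\mid\F_{t-h}]}\ge\frac{N_h}{C(N_h+h)} .
\]
By Lemma \ref{zeroone}, $u_t(x)>0$ almost surely on $\{U_t\ne\emptyset\}$. The statement about full measure follows from Fubini's theorem.

If $\gamma>\gamma_c$, choose $\eps>0$ with $\kappa-\eps>1$. By Proposition \ref{unif}, almost surely for all $t>0$ and $x\in\R$, we have $u_t(x)\ge\frac12N_h-h^{\kappa-\eps}$ for small $h$. By \eqref{Nh}, the right-hand side is positive for small $h$ whenever $U_t\ne\emptyset$.
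\end{proof}

\section{Proof of Theorem \ref{thm3}}

Throughout this section $\gamma<1/2$. The upper bound on the dimension will follow from Lemma \ref{count}. For the lower bound, we must show that a bump of height comparable to $h^\kappa$ appears in a given unit interval within a time not much longer than $h^\theta$. We divide the interval into cells of width $h^{1/\alpha}$, each of which makes its own attempts. The attempts are not independent, but the martingales driving them are orthogonal, and this is enough.

\begin{lemma}\label{birth}
Let $R\in\N$, $J>0$ and $0<\eps<\theta$. There are constants $\delta,c>0$ such that the following holds for all large integers $n$. Let $h=n^{-\alpha}$ and $\ell=h^{\theta-\eps}$. Then for all $s\ge0$,
\[
\PP\Big(\ip{u_v}w>J\text{ and }\max_{[R,R+1]}u_v<\delta h^\kappa\text{ for all }v\in[s,s+\ell]\Big)\le2\exp(-ch^{-\eps}).
\]
\end{lemma}

\begin{proof}
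Fix a non-zero smooth $\phi$ with $0\le\phi\le\mathbf 1_{[0,1]}$. Let $r=1/n=h^{1/\alpha}$ and
\[
\phi_i(y)=\phi\Big(\frac{y-R}r-i\Big),\qquad0\le i<n .
\]
By Lemma \ref{test} and scaling, there is a constant $c_1>0$, depending only on $\alpha$, $\phi$ and $R$, such that
\begin{equation}\label{cell}
L\phi_i(y)+\frac{A_\phi}h\phi_i(y)^2\ge\frac{c_\phi r}{(r+|y-R-ir|)^{1+\alpha}}\ge\frac{2c_1}h\phi_i(y)+c_1rw(y).
\end{equation}
Put $b=\delta h^\kappa$ and $m=2rb=2\delta h^\theta$. Then $b^{2\gamma-1}/(2m)=\delta^{2\gamma-2}/(4h)$, and we choose $\delta$ so small that this is at least $A_\phi/h$.

Let $\tau$ be the first time $v\ge s$ at which $\ip{u_v}w\le J$ or $\max_{[R,R+1]}u_v\ge b$. We work on $\{\tau>s\}$, with times $v\in[s,\tau]$. For such times, $\xi^i_v=\ip{u_v}{\phi_i}/m$ lies in $[0,1/2]$, and $u_v^{2\gamma}\ge b^{2\gamma-1}u_v$ on $[R,R+1]$. Let $F(\xi)=\xi+\xi^2$. On $[0,1/2]$ we have $1\le F'\le2$ and $F(\xi)\le\min\{2\xi,3/4\}$. By \eqref{weak} and \eqref{cell}, the drift of $F(\xi^i_v)$ is
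\[
\frac{F'(\xi^i_v)}m\ip{u_v}{L\phi_i}+\frac{\ip{u_v^{2\gamma}}{\phi_i^2}}{m^2}
\ge\frac{F'(\xi^i_v)}m\Big\langle u_v,L\phi_i+\frac{A_\phi}h\phi_i^2\Big\rangle
\ge\frac{c_1}hF(\xi^i_v)+\frac{c_1rJ}m .
\]
Define
\[
g(v)=\exp\Big(-\frac{c_1}h\Big(v-s-\frac\ell2\Big)^+\Big),\qquad G^i_v=1-g(v)F(\xi^i_v)\in[1/4,1].
\]
Since $-g'\le c_1g/h$ and $G^i_v\le1$, the drift of $G^i_v$ is at most $-c_1rJg(v)G^i_v/m$. As $\phi_i\phi_j=0$ for $i\neq j$, the processes $G^i$ have zero mutual brackets, by \eqref{weak}. Since $nr=1$, It\^o's formula shows that
\[
\exp\Big(\frac{c_1J}m\int_s^vg(v')\,\dd v'\Big)\prod_{i=0}^{n-1}G^i_v,\qquad s\le v\le s+\ell,
\]
stopped at $\tau$, is a bounded non-negative supermartingale whose initial value is at most $1$.

Because $\theta<1$, we have $\ell/h\ge h^{-\eps}$, and hence $ng(s+\ell)\le1/2$ for large $n$. On $\{\tau>s+\ell\}$ the final value of the product is then at least $1/2$, while the integral of $g$ is at least $\ell/2$. It follows that
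\[
\PP(\tau>s+\ell)\le2\exp\Big(-\frac{c_1J\ell}{2m}\Big)=2\exp\Big(-\frac{c_1J}{4\delta}h^{-\eps}\Big).\qedhere
\]
\end{proof}

We will also need a standard bound for Cantor sets \cite[Example 4.6]{Falconer}. Suppose that $E_0\supset E_1\supset\cdots$ are finite unions of disjoint closed intervals whose maximal lengths tend to zero. Suppose that each interval of $E_{j-1}$ contains at least $N_j\ge2$ intervals of $E_j$, separated by gaps of at least $d_j$, where $d_j$ is strictly decreasing. Then
\begin{equation}\label{cantor}
\dim\bigcap_jE_j\ge\liminf_{j\to\infty}\frac{\log(N_1\cdots N_{j-1})}{-\log(N_jd_j)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
We begin with the upper bound. In the setting of Lemma \ref{count}, there are at most $C/h_k$ intervals of generation $k$, and so
\[
\E\Big[\sum_{n,I}|I|^{\theta+2\eps}\,\mathbf 1_{B(n,I)}\Big]\le C_K\sum_{n\in\Z}w(n)\sum_{k\ge K}k^4h_k^\eps<\infty .
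\]
On $\Omega_K$, for every $n_0$, the set $Z\cap[2t_0,t_1]$ is covered by the intervals $I$ for which $B(n,I)$ occurs for some $|n|\ge n_0$. The sum of $|I|^{\theta+2\eps}$ over this cover tends to zero almost surely as $n_0\to\infty$. Hence $\dim(Z\cap[2t_0,t_1])\le\theta+2\eps$ on $\Omega_K$. Letting $K\to\infty$, and then $\eps,t_0\downarrow0$ and $t_1\uparrow\infty$ along sequences, we conclude that $\dim Z\le\theta$ almost surely.

For the lower bound, fix $\eps\in(0,\theta)$, and choose $\eps'\in(0,\kappa)$ with $(1+\eps)(\kappa-\eps')>\kappa$. We use the notation $h=n^{-\alpha}$ and $\ell=h^{\theta-\eps}$. By the Borel--Cantelli lemma, the following holds almost surely. For all $R,t_1\in\N$ and all rational $J>0$, once $n$ is large enough, the event in Lemma \ref{birth} fails for every $s\in\ell\Z\cap[0,t_1]$. We fix an outcome for which this holds, together with the conclusion of Lemma \ref{reg} and that of Proposition \ref{unif} for $\eps'$ and all rational $t_0,t_1$.

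Let $I$ be as in the statement of the theorem. By continuity, it contains a compact interval $E_0$ of positive length on which $\ip{u_v}w$ exceeds some rational $J>0$. Let
\[
O_R=\{v:U_v\cap[R,R+1]\ne\emptyset\}.
\]
We claim that, for each $R\in\N$ and all large $n$, every subinterval of $E_0$ of length $3\ell$ contains a closed interval of length $h^{1+\eps}/2$ which lies in $O_R$.

Indeed, the last two thirds of such a subinterval contain an interval $[s,s+\ell]$ with $s\in\ell\Z$. They therefore contain a time $v$ such that $u_v(x)\ge\delta h^\kappa$ for some $x\in[R,R+1]$. Put $h'=h^{1+\eps}$, so that $(h')^{\kappa-\eps'}=o(h^\kappa)$. For large $n$, Proposition \ref{unif} gives $P_{h'}u_{v-h'}(x)\ge\delta h^\kappa/2$. If $h'/2\le h''\le h'$, then $p_{h''}\ge cp_{h'}$ by \eqref{kernel}. A second application of the proposition gives
\[
u_{v-h'+h''}(x)\ge\tfrac12P_{h''}u_{v-h'}(x)-(h')^{\kappa-\eps'}\ge\tfrac14c\,\delta h^\kappa-o(h^\kappa)>0 .
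\]
Thus $[v-h'/2,v]\subset O_R$. As $h'<\ell$, the claim follows.

We now choose integers $n_1<n_2<\cdots$ inductively. Write $\ell_j=n_j^{-\alpha(\theta-\eps)}$ and $\lambda_j=n_j^{-\alpha(1+\eps)}/2$, and let $\lambda_0$ be the length of $E_0$. Suppose that $E_{j-1}$ is a finite union of intervals of length $\lambda_{j-1}$. Take $n_j$ so large that the claim holds with $R=j$, that $\log n_j\ge j|\log\lambda_{j-1}|$, and that
\[
N_j:=\lfloor\lambda_{j-1}/(6\ell_j)\rfloor\ge2 .
\]
In each interval of $E_{j-1}$ we can then find $N_j$ closed intervals of length $\lambda_j$ which lie in $O_j$ and are separated by gaps of at least $d_j=3\ell_j$. Let $E_j$ be the union of all these intervals.

Every point of $\bigcap_jE_j$ belongs to all of the sets $O_j$, and hence to $Z\cap I$. Moreover, as $j\to\infty$,
\[
\log N_{j-1}\sim\alpha(\theta-\eps)\log n_{j-1},\qquad-\log(N_jd_j)\sim\alpha(1+\eps)\log n_{j-1}.
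\]
By \eqref{cantor}, $\dim(Z\cap I)\ge(\theta-\eps)/(1+\eps)$. Letting $\eps\downarrow0$ along a sequence finishes the proof.
\end{proof}

\end{document}
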